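# The 16π conjecture for sphere eversions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Kusner's conjecture that the sphere can be turned inside out through immersions of Willmore energy at most $16\pi$. More strongly, the space of all immersed spheres in $\mathbb R^3$ with energy at most $16\pi$ is path connected. Between $12\pi$ and $16\pi$ the sublevel sets have exactly six components, and above $16\pi$ they have at most three. In $S^3$ every sublevel set is path connected. The proof uses an integer invariant of immersed spheres defined by the spectrum of a Dirac operator.

## 1. Introduction

Let $\mathrm{Imm}$ be the space of smooth immersions $f:S^2\to\mathbb R^3$ with the $C^\infty$ topology. Put
$$\mathcal W(f)=\int_{S^2}H^2\,d\mu_f,\qquad H=\tfrac12(\kappa_1+\kappa_2),\qquad I(E)=\{f\in\mathrm{Imm}:\mathcal W(f)\le E\}.$$
An *eversion* is a path in $\mathrm{Imm}$ from the inclusion $e$ to $-e$.

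### Previous results

Smale [Sm] proved that eversions exist. Every eversion has a quadruple point [MB], so by the Li–Yau inequality [LY] it reaches energy at least $16\pi$. In 1984 Kusner conjectured that some eversion stays in $I(16\pi)$; see [MS, §1.6] and [Ri, Open Problem 4].

Kusner [Ku] realized Morin's halfway model as a Willmore immersion $M$ with $\mathcal W(M)=16\pi$. It satisfies $\rho\circ M=M\circ\sigma$ for a rotation $\rho$ and an orientation-reversing diffeomorphism $\sigma$. An eversion through $M$ was computed numerically in [F+]. Hirsch and Mäder-Baumdicker [HM] proved that $M$ has Morse index one.

There have been two analytic approaches to the conjecture.

* **Min-max.** Kuwert, Lamm and Li [KLL] proved Palais–Smale conditions for superquadratic approximations of $\mathcal W$. Using a related approximation, Rivière [Ri] expressed the min-max cost of eversion through energies of possibly singular Willmore spheres. Its value remained unknown.
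* **Willmore flow.** By Kuwert and Schätzle [KS], $I(E)$ has two components for $4\pi\le E\le8\pi$. Mäder-Baumdicker and Seidel [MS] proved that it has four for $8\pi<E\le12\pi$. They asked for the components when $12\pi<E\le16\pi$.

### New results

**Theorem A.** *The set $I(16\pi)$ is path connected. In particular, there is an eversion along which $\mathcal W\le16\pi$. Moreover:*

*(a) every eversion is homotopic, with fixed endpoints, to an eversion in $I(16\pi)$;*

*(b) some eversion equals $M$ at one time and has $\mathcal W<16\pi$ at all other times.*

Part (a) answers Rivière's version of the problem, in which the homotopy class of the eversion is prescribed.

**Theorem B.** *The number of path components of $I(E)$ is as follows.*

| $E$ | $[4\pi,8\pi]$ | $(8\pi,12\pi]$ | $(12\pi,16\pi)$ | $16\pi$ | $(16\pi,\infty)$ |
|---|---|---|---|---|---|
| components | 2 | 4 | 6 | 1 | at most 3 |

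*For every $E\ge12\pi$, any two elements of $I(E)$ can be joined in $I(E+4\pi)$. The constant $4\pi$ cannot be lowered.*

The first two columns are the results of [KS] and [MS]. We do not determine the exact number of components for $E>16\pi$.

**Theorem C.** *Every immersion $f:S^2\to S^3$ can be joined to the standard equator by a regular homotopy along which the Willmore energy $\int(1+H^2)\,d\mu$ never exceeds its initial value.*

### Method

A conformal immersion corresponds to a nowhere vanishing solution of $D\psi=U\psi$. Here $D$ is the Dirac operator of the round sphere, and $\mathcal W=\int U^2$. We record *which* eigenvalue of $D-U$ vanishes, and call its label the index.

The main step is that the index is the only obstruction to joining two immersions below a given energy (Theorem 5.2). Inverting a surface close to its highest point splits off from $U$ a standard bubble of energy $4\pi$. Since the eigenvalues are monotone in $U$, this permits an induction on the index. Explicit surfaces of energy $16\pi$ then connect neighbouring indices.

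The spinor formalism is taken from [KPP, FLPP, CPS]. The study of $\ker(D-U)$ for spheres goes back to Taimanov [Ta]. Section 3 combines Hopf's quadratic differential argument with transversality in the style of Uhlenbeck [Uh]. The energy lower bound in Proposition 5.1 is equivalent to a recent eigenvalue inequality of Martynyuk [Ma], whose first case is due to Bär [Bä]. Our induction reproves it.

## 2. The index

### Spinors

Identify $\mathbb R^3=\operatorname{Im}\mathbb H$, and write $\langle a,b\rangle=\operatorname{Re}(\bar ab)$. Let $da$ be the round area form and $\|\cdot\|$ the $L^2(da)$ norm. The normal $N$ of an immersion is determined by the orientation of $S^2$. The sign of $H$ is chosen so that $e$ has $N=e$ and $H=1$.

A *spinor* is a function $\psi:S^2\to\mathbb H$. Spinors form a right $\mathbb H$-vector space. Dimensions of eigenspaces and multiplicities are always quaternionic. Define $D$ by
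$$(D-1)\psi\;da=-de\wedge d\psi .$$
Then
$$d(\bar\chi\,de\,\psi)=(\bar\chi\,D\psi-\overline{D\chi}\,\psi)\,da. \tag{1}$$
The operator $D$ is the Dirac operator of the round sphere, and it is elliptic and self-adjoint. Its eigenvalues are $\pm l$, each with multiplicity $l$, for $l=1,2,\dots$. The eigenspace for $+l$ consists of the homogeneous polynomials of degree $l-1$ with $\mathbf i\partial_1\psi+\mathbf j\partial_2\psi+\mathbf k\partial_3\psi=0$.

Every conformal immersion satisfies $df=\bar\psi\,de\,\psi$ for a nowhere vanishing spinor $\psi$, unique up to sign. By (1), such a form is closed exactly when $D\psi=U\psi$ for a real function $U$, the *potential*. Conversely, each nowhere vanishing solution with $U$ smooth and real gives a conformal immersion, unique up to translation.

From $N=\psi^{-1}e\psi$ one computes $df\wedge dN=2U|\psi|^2N\,da$. Since also $df\wedge dN=2H|\psi|^4N\,da$, we have
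$$U=H|\psi|^2,\qquad \mathcal W(f)=\|U\|^2 .$$
The product rule gives, for $g:S^2\to\mathbb H$,
$$\bar\psi\,(D-U)(\psi g)\,da=-df\wedge dg. \tag{2}$$
Thus $m(f):=\dim\ker(D-U)=\dim\{g:df\wedge dg=0\}$ does not depend on the parametrization.

We use two results from [FLPP]. First, for smooth $U$, a nonzero solution of $D\psi=U\psi$ has finitely many zeros. Second, the quaternionic Plücker formula for genus $0$ and degree $-1$ gives
$$\mathcal W(f)\ge4\pi\,m(f)^2. \tag{3}$$

### Eigenvalues

Let $\mathcal P$ be the space of bounded measurable real functions on $S^2$, equipped with the $L^2$ norm. By perturbation theory [Ka, Ch. VII], the eigenvalues of $D-U$ have a unique labelling
$$\dots\le\mu_0(U)\le\mu_1(U)\le\mu_2(U)\le\dots$$
by $\mathbb Z$ that is continuous in the $L^\infty$ norm and has $\mu_0(0)=-1$, $\mu_1(0)=1$. Along $U+tw$ the analytic eigenvalue branches have derivative $-\int w|\phi|^2$, where $\phi$ is a unit eigenspinor. Hence
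$$U\le U'\ \Longrightarrow\ \mu_j(U)\ge\mu_j(U'),\qquad\qquad \mu_j(U+c)=\mu_j(U)-c\quad(c\in\mathbb R).$$
The identity $D(e\psi)=-eD\psi$ gives $\mu_j(-U)=-\mu_{1-j}(U)$. The operator $D$ commutes with the spin action of rotations and with pullback by the antipodal map. So $\mu_j$ is invariant under $O(3)$.

Put
$$J(U)=\{j:\mu_j(U)=0\},\qquad n(U)=\max\{j:\mu_j(U)<0\}.$$

Suppose $D-U$ is invertible. By duality and interpolation, its inverse $G$ maps $W^{-1/2,2}$ to $W^{1/2,2}$, hence $L^{4/3}$ to $L^4$. A solution of $(D-U-tR)\phi=0$ satisfies $\phi=tG(R\phi)$. Hölder's inequality, applied for $0\le t\le1$, therefore shows for $R\in\mathcal P$:
$$\|R\|\,\|G\|_{L^{4/3}\to L^4}<1\ \Longrightarrow\ D-U-R\text{ is invertible and }n(U+R)=n(U). \tag{4}$$
Applying this to the potentials $U+c$ shows that every $\mu_j$ is continuous on $\mathcal P$. In particular $J(U')\subset J(U)$ for $U'$ near $U$. It follows that $J$ is constant along any path on which its cardinality is constant.

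### The index of an immersion

Every immersion becomes conformal after an orientation-preserving reparametrization. Normalized at three points, this reparametrization depends continuously on the immersion, and it is isotopic to the identity [EE].

Define the *index set* $J(f)$ to be $J(U)$, where $U$ is the potential of a conformal reparametrization of $f$. This is well defined, because the conformal group $PSL_2(\mathbb C)$ is connected and $|J(U)|=m(f)$. It is a nonempty interval of integers.

For $p\notin f(S^2)$ let $f_p=(f-p)^{-1}$, the quaternionic inverse. This is the image of $f$ under an orientation-preserving Möbius transformation, so $\mathcal W(f_p)=\mathcal W(f)$. If $f$ is conformal with spinor $\psi$, then $df_p=-f_p\,df\,f_p$ shows that $f_p$ has spinor $\psi f_p$. For imaginary $v$ we have $df\,v\wedge df=2\langle v,N\rangle|\psi|^4da$. So (2) gives the potential of $f_p$:
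$$U_p=U-2|\psi|^2\,\frac{\langle f-p,N\rangle}{|f-p|^2}. \tag{5}$$

**Lemma 2.1.**

*(a) $J(f')\subset J(f)$ for $f'$ near $f$. On $\{\mathcal W<16\pi\}$, the set $J$ is a single integer and is locally constant.*

*(b) $J(e)=\{1\}$, and $J$ is invariant under rotations of $\mathbb R^3$. For every orientation-reversing diffeomorphism $\sigma$ we have $J(-f)=J(f\circ\sigma)=1-J(f)$.*

*(c) $m(f_p)=m(f)$. The set $J(f_p)$ is locally constant in $p$, and equals $J(f)$ on the unbounded component of $\mathbb R^3\setminus f(S^2)$.*

*Proof.* Part (a) follows from continuity and (3).

For (b), the potentials of $e$ and $-f$ are $1$ and $-U$, and rotations do not change potentials. We may take $\sigma$ to be the antipodal map. Then $f\circ\sigma$ has potential $-U\circ\sigma$.

For (c), $m(f)-1$ is the dimension of the space of closed $\mathbb H$-valued $1$-forms $\omega$ with $df\wedge\omega=0$. The map $\omega\mapsto(f-p)\omega$ is an isomorphism onto the corresponding space for $f_p$. Finally, $U_p$ depends continuously on $p$ and tends to $U$ as $p\to\infty$. ∎

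Since $J(e)=\{1\}$ and $J(-e)=\{0\}$, part (a) recovers the lower bound $16\pi$ for eversions.

## 3. From potentials to immersions

**Lemma 3.1.** *Let $U$ be smooth, let $\psi\not\equiv0$ solve $D\psi=U\psi$, and let $S$ be a set of at most three zeros of $\psi$. Suppose a distribution $\chi$ satisfies*
$$(D-U)\chi=\sum_{x\in S}c_x\delta_x\quad(c_x\in\mathbb H),\qquad \langle\psi,\chi\rangle=0\ \text{ on }S^2\setminus S.$$
*Then $\chi=\psi q$ for a constant $q\in\operatorname{Im}\mathbb H$, and all $c_x$ vanish.*

*Proof.* By elliptic regularity, $\chi$ is smooth off $S$ and lies in $L^r$ for $1<r<2$. Let $y$ be a real coordinate vanishing at $x\in S$. Near $x$ we have $(D-U)(y\chi)=[D,y]\chi\in L^r$. So $y\chi\in W^{1,r}$, and $y\,d\chi\in L^r$ on a punctured neighbourhood of $x$. Consequently $|\psi||d\chi|+|d\psi||\chi|$ is integrable.

Let $df=\bar\psi\,de\,\psi$. Off the finite zero set of $\psi$, the function $g=\psi^{-1}\chi$ is imaginary, and $df\wedge dg=0$ by (2). In conformal coordinates this reads $\partial_2g=-N\partial_1g$. Taking real parts shows that $dg$ is tangential. So $\partial_2g=-N\times\partial_1g$, whereas $\partial_2f=N\times\partial_1f$.

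In $\mathbb R^3\otimes\mathbb C$ this means $g_z=\kappa f_{\bar z}$ and $g_{\bar z}=\bar\kappa f_z$ for a complex function $\kappa$. Let $Q=f_z\cdot g_z=\kappa|f_z|^2$, using the complex bilinear product. Since $f_{z\bar z}$ is normal and $f_z\cdot f_z=0$,
$$Q_{\bar z}=f_{z\bar z}\cdot g_z+f_z\cdot(\bar\kappa f_z)_z=0 .$$
Also $|Q|\le C(|\psi||d\chi|+|d\psi||\chi|)$. Hence $Q\,dz^2$ is holomorphic off $S$, with at most simple poles on $S$. A nonzero meromorphic quadratic differential on the sphere has at least four poles, counted with multiplicity. Thus $Q=0$, and $g$ is constant. ∎

For a finite-dimensional space $F$ of smooth real functions, let
$$\mathcal M_F=\{(U,\psi)\in F\times W^{3,2}:\ D\psi=U\psi,\ \psi\not\equiv0\}.$$
By elliptic estimates its topology is the $C^\infty$ topology.

We use the following general position fact. Suppose a closed subset of a connected manifold is the $C^1$ image of a manifold of dimension two less. Then its complement is dense and path connected.

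**Lemma 3.2.** *Let $\mathcal K\subset\mathcal M_{F_0}$ be compact. For a suitable $F\supset F_0$, some open neighbourhood $\mathcal O$ of $\mathcal K$ in $\mathcal M_F$ is a finite-dimensional manifold with the following property. In every connected open subset of $\mathcal O$, the pairs with nowhere vanishing $\psi$ form a dense, path connected set.*

*Given one pair in $\mathcal K$ and two zeros of its spinor, we can also arrange that evaluation at these two points, $\mathcal O\to\mathbb H^2$, is a submersion at that pair.*

*Proof.* Consider
$$\Phi(U,\psi,q)=(D-U)\psi-\psi q\in W^{2,2},\qquad q\in\operatorname{Im}\mathbb H .$$
The integral $\int\bar\psi(D-U)\psi$ is real, so $\Phi=0$ and $\psi\not\equiv0$ force $q=0$. Thus $\mathcal M_F$ is the zero set of $\Phi$ in $\{\psi\not\equiv0\}$.

Fix $(U,\psi)\in\mathcal K$ and a set $S$ of at most two zeros of $\psi$. The linearization of $\Phi$, together with evaluation on $S$, is
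$$(w,\phi,q)\mapsto\big((D-U)\phi-w\psi-\psi q,\ \phi|_S\big).$$
Already for $w=0$ its range is closed and of finite codimension. Let $w$ range over all smooth real functions. An annihilator $(\chi,-c)$ of the range then satisfies the hypotheses of Lemma 3.1, and $\chi$ is orthogonal to $\psi\operatorname{Im}\mathbb H$. So the annihilator is zero. Hence the map is onto, and finitely many functions $w$ suffice.

Surjectivity is an open condition, and it persists when $F$ is enlarged. By compactness, a single $F$ works for all points of $\mathcal K$ and all $S$ with $|S|\le1$. We may include the given two-point set as well.

Then $\mathcal K$ has a manifold neighbourhood $\mathcal O$ such that $0$ is a regular value of the $C^1$ map
$$\mathcal O\times S^2\to\mathbb H,\qquad (U,\psi,x)\mapsto\psi(x).$$
Its zero set has dimension $\dim\mathcal O-2$, and the projection of this set to $\mathcal O$ is closed. General position finishes the proof. ∎

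**Corollary 3.3.** *Let $U_t$, $0\le t\le1$, be a path in a finite-dimensional space of smooth functions, with $J(U_t)\ne\emptyset$ and $\|U_t\|^2<E$. Then any conformal immersions with potentials $U_0$ and $U_1$ can be joined in $\{\mathcal W<E\}$.*

*Proof.* The set $\mathcal K=\{(U_t,\psi):D\psi=U_t\psi,\ \|\psi\|=1\}$ is compact. It maps onto the connected set $\{U_t\}$ with connected fibres, so it is connected. Apply Lemma 3.2 to a connected open neighbourhood of $\mathcal K$ on which $\|U\|^2<E$. ∎

Now let $U$ be smooth with $V=\ker(D-U)\neq0$. Let $\Pi$ be the orthogonal projection onto $V$, and let $V^\times$ be the set of nowhere vanishing elements of $V$. For smooth real $w$, define a Hermitian endomorphism of $V$ by $A_w\phi=\Pi(w\phi)$.

**Lemma 3.4.**

*(a) $A_w$ has simple spectrum for an open dense set of $w$.*

*(b) If $V^\times\ne\emptyset$, then $V^\times$ is path connected. Moreover, for a dense set of $w$ the spectrum of $A_w$ is simple and all its eigenvectors lie in $V^\times$.*

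*(c) If $\dim V=2$, then every Hermitian endomorphism of $V$ has the form $A_w$.*

*Proof.* Let $0\ne\psi\in V$. If $\chi\in V$ is real-orthogonal to all $A_w\psi$, then $\langle\psi,\chi\rangle\equiv0$. By Lemma 3.1, $\chi\in\psi\mathbb H$. Therefore
$$\{A_w\psi: w\in C^\infty\}\supset V\cap(\psi\mathbb H)^\perp. \tag{6}$$

(a) By (6), on any subspace of dimension at least two the compression of some $A_w$ is not scalar. So any multiple eigenvalue can be split by a small change of $w$.

(b) Evaluation $V\to\mathbb H$ is onto at every point. Thus $\{(\phi,x):\phi(x)=0\}$ is a manifold of real dimension $\dim_{\mathbb R}V-2$. Hence $V^\times$ is open, dense and path connected. By (6), each simple eigenline of $A_w$ depends submersively on $w$. So the condition that it be spanned by an element of $V^\times$ is open and dense.

(c) Otherwise a nonzero Hermitian form annihilates every $A_w$. Diagonalizing it gives an orthonormal basis with $c_1|\psi_1|^2+c_2|\psi_2|^2\equiv0$ and $(c_1,c_2)\neq0$. Integration gives $c_1=-c_2$. Then $\langle\psi_1+\psi_2,\psi_1-\psi_2\rangle\equiv0$, contrary to Lemma 3.1. ∎

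**Lemma 3.5.**

*(a) If $U$ is smooth and $k\in J(U)$, then $U$ is a limit of potentials of immersions with index set $\{k\}$.*

*(b) Every immersion $f$ that is not a round sphere can be joined in $I(\mathcal W(f))$ to an immersion of smaller energy.*

*(c) If the mean curvature of $f$ changes sign, then for each $k\in J(f)$ the endpoint in (b) can be chosen with index set $\{k\}$.*

*Proof.* Label the eigenvalues of $A_w$ in nonincreasing order as $\alpha_k(w)$, $k\in J(U)$. Suppose they are simple. Analytic perturbation theory gives $\mu_k(U+tw)=-t\alpha_k(w)+O(t^2)$ for $t\ge0$. It also gives eigenspinors $\psi_t$, smooth up to $t=0$, such that $\psi_0$ is an eigenvector of $A_w$. Put
$$U_t=U+tw+\mu_k(U+tw).$$
Then $D\psi_t=U_t\psi_t$, and $J(U_t)=\{k\}$ for small $t>0$. Part (a) follows from the density statement in Lemma 3.2, applied at $(U_t,\psi_t)$.

For (b) and (c), take $f$ conformal with potential $U$. We have
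$$\tfrac12\tfrac{d}{dt}\Big|_{t=0}\|U_t\|^2=L_k(w):=\int U\,\big(w-\alpha_k(w)\big)\,da .$$
It suffices to find $w$ with $L_k(w)<0$. Indeed, $L_k$ is continuous, so we may then take $w$ as in Lemma 3.4(b). We join the spinor of $f$ to $\psi_0$ inside $V^\times$, at constant energy, and continue along $\psi_t$.

(b) Suppose $L_k(w)\ge0$ for all $k$ and $w$. Replacing $w$ by $-w$ shows that all $L_k$ vanish identically. If $\dim V\ge2$, a choice of $w$ with distinct eigenvalues gives $\int U=0$. Then $\int Uw=0$ for all $w$, so $U=0$, which is impossible. If $\dim V=1$, we get $U=c|\psi|^2$. Then $H$ is constant, and $f$ is round by Hopf's theorem.

(c) Choose a nonzero $w_0\ge0$ supported in $\{U<0\}$ and a nonzero $w_1\le0$ supported in $\{U>0\}$. Then $\alpha_k(w_0)\ge0\ge\alpha_k(w_1)$. So some convex combination $w$ has $\alpha_k(w)=0$, and $L_k(w)=\int Uw<0$. ∎

## 4. Bubbles and inversions

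Fix a stereographic coordinate $z$. The round metric is $\lambda^2|dz|^2$ with $\lambda=2/(1+|z|^2)$. Define the *bubble*
$$B_\varepsilon=\frac{\varepsilon(1+|z|^2)}{\varepsilon^2+|z|^2},$$
which is the conformal factor of the dilation $\tau(z)=z/\varepsilon$. It is smooth and positive, and $\|B_\varepsilon\|^2=4\pi$. As $\varepsilon\to0$, it tends to zero weakly in $L^2$ and strongly in $L^r$ for $r<2$. In particular
$$\|U+sB_\varepsilon\|^2\to\|U\|^2+4\pi s^2, \tag{7}$$
uniformly for $U$ in compact subsets of $\mathcal P$.

**Lemma 4.1.** *Let $U\in\mathcal P$ with $D-U$ invertible, and let $s\in(-2,2)\setminus\{\pm1\}$. There is $\eta>0$ such that, for $\varepsilon<\eta$ and $R\in\mathcal P$ with $\|R\|<\eta$, the operator $D-U-sB_\varepsilon-R$ is invertible and*
$$n(U+sB_\varepsilon+R)=n(U)+\begin{cases}1,&s>1,\\0,&|s|<1,\\-1,&s<-1.\end{cases}$$
*Moreover, $(D-U-sB_\varepsilon)^{-1}\to(D-U)^{-1}$ in operator norm on $L^2$.*

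*Proof.* Put $G=(D-U)^{-1}$, $b=B_\varepsilon^{1/2}$ and $K=bGb$.

Regard $\tau$ as a conformal immersion onto the unit sphere. Its spinor $\theta$ has $|\theta|^2=B_\varepsilon$, and its potential is $B_\varepsilon$. Formula (2) with $g=\chi\circ\tau$ gives
$$D\big(\theta\,(\chi\circ\tau)\big)=B_\varepsilon\,\theta\,\big((D\chi)\circ\tau\big).$$
So the unitary map $\chi\mapsto b\,\theta\,(\chi\circ\tau)$ conjugates $D^{-1}$ to $bD^{-1}b$.

Since $G:L^2\to L^6$ is bounded and $\|b\|_{L^3}\to0$, the operators $bG$ and $Gb=(bG)^*$ tend to zero in norm on $L^2$. The same holds with $D^{-1}$ in place of $G$. Hence
$$K-bD^{-1}b=(bD^{-1})\,U\,(Gb)\to0 .$$
So $K$ has one simple eigenvalue tending to $1$ and one tending to $-1$. All others have modulus at most $\frac12+o(1)$.

Multiplication by $b$ identifies $\ker(D-U-tB_\varepsilon)$ with $\ker(1-tK)$. Each $\mu_j(U+tB_\varepsilon)$ is strictly decreasing in $t$. Counting the zeros for $t$ between $0$ and $s$ proves the formula when $R=0$.

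Finally,
$$(D-U-sB_\varepsilon)^{-1}=G+s\,Gb\,(1-sK)^{-1}\,bG .$$
This converges to $G$ on $L^2$. It is uniformly bounded from $L^{4/3}$ to $L^4$, because $\|b\|_{L^4}$ is constant. Now (4) handles $R$. ∎

Let $f$ be a conformal immersion, and suppose $x_0$ is the only preimage of $f(x_0)$. After rotating the domain, translating and scaling, we may assume that $x_0$ is the point $z=0$, that $f(x_0)=0$, and that the induced metric $\ell^2|dz|^2$ has $\ell(0)=1$. Let $U^\pm_\varepsilon$ be the potential (5) for $p=\pm\varepsilon N(x_0)$. Let $U_0$ be given by (5) with $p=0$, away from $x_0$.

**Lemma 4.2.**

*(a) The function $U_0$ is bounded, $\|U_0\|^2=\mathcal W(f)-4\pi$, and*
$$U^\pm_\varepsilon=U_0\pm B_\varepsilon+R^\pm_\varepsilon\quad\text{with}\quad\|R_\varepsilon^\pm\|\to0 .$$

*(b) For small $\varepsilon$ we have $J(U^-_\varepsilon)=J(U^+_\varepsilon)-1$. That is, $J(f_p)$ drops by one when $p$ crosses a single sheet of $f$ against the normal.*

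*Proof.* (a) Write $N_0=N(x_0)$ and $t=\pm\varepsilon$. Near $z=0$, uniformly in $t$,
$$\langle f,N\rangle=O(|z|^2),\qquad \ell\,\langle N_0,N\rangle=1+O(|z|),\qquad |f-tN_0|^2=(|z|^2+t^2)(1+O(|z|)).$$
Since $\ell=\lambda|\psi|^2$, formula (5) gives
$$\lambda U^\pm_\varepsilon=\frac{2t}{|z|^2+t^2}+O(1)=\pm\lambda B_\varepsilon+O(1).$$
So $U^\pm_\varepsilon\mp B_\varepsilon$ is uniformly bounded on $S^2$. It converges to $U_0$ pointwise off $x_0$, hence in $L^2$. The energy identity follows from (7) and the Möbius invariance of $\mathcal W$.

(b) We first show that $\nu:=\dim\ker(D-U_0)\le m(f)-1$.

Let $\phi\in\ker(D-U_0)$ and $h=\psi^{-1}\phi$. Then $h\in W^{1,r}$ for all $r<\infty$, and $h$ is smooth off $x_0$. Away from $x_0$, the immersion $f^{-1}$ (quaternionic inverse) has spinor $\psi f^{-1}$ and potential $U_0$. Since $\phi=(\psi f^{-1})(fh)$, formula (2) gives $d(f^{-1})\wedge d(fh)=0$. Hence the form
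$$\omega=f^{-1}d(fh)=f^{-1}df\,h+dh$$
is closed off $x_0$ and satisfies $df\wedge\omega=0$.

By Stokes' theorem on $\{|z|\ge r\}$, the integral of $\omega$ over $\{|z|=r\}$ is zero. As $r\to0$ this integral tends to $-2\pi N_0h(x_0)$. So $h(x_0)=0$, and the Hölder continuity of $h$ gives $\omega\in L^2$.

A point has zero capacity, so $\omega$ is weakly closed on $S^2$. Thus $\omega=dg$ with $g\in W^{1,2}$, and $\psi g\in\ker(D-U)$ by (2). The linear map $\phi\mapsto dg$ is injective, since $\omega=0$ forces $fh$ to be constant, hence zero. This proves $\nu\le m(f)-1$.

Now put $n=n(U_0)$. For small $\delta>0$ the operators $D-U_0\mp\delta$ are invertible, with $n(U_0-\delta)=n$ and $n(U_0+\delta)=n+\nu$. We have
$$U_0-\delta+(\pm1-\tfrac12)B_\varepsilon+R^\pm_\varepsilon\ \le\ U^\pm_\varepsilon\ \le\ U_0+\delta+(\pm1+\tfrac12)B_\varepsilon+R^\pm_\varepsilon .$$
Monotonicity and Lemma 4.1 give
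$$J(U^+_\varepsilon)\subset\{n+1,\dots,n+\nu+1\},\qquad J(U^-_\varepsilon)\subset\{n,\dots,n+\nu\}.$$
By Lemma 2.1(c), both left sides have $m(f)\ge\nu+1$ elements. So both inclusions are equalities. ∎

## 5. Connectedness at fixed index

Define
$$\mathcal S_k(E)=\{U\in\mathcal P:\ \mu_k(U)\le0,\ \|U\|^2<E\}.$$

**Proposition 5.1.** *The set $\mathcal S_k(E)$ is nonempty exactly when $E>4\pi\max(k,0)$, and it is then path connected. If $k\ge1$ and $E>4\pi k$, there are an immersion $f$ and a point $p$ with*
$$\mathcal W(f)<E,\qquad J(f)=\{k\},\qquad J(f_p)=\{k-1\}.$$

*Proof.* Monotonicity and the convexity of the norm give:

$(*)$ If $U\in\mathcal S_k(E)$, $U\le U'$ and $\|U'\|^2<E$, then the segment from $U$ to $U'$ lies in $\mathcal S_k(E)$.

Path components of $\mathcal S_k(E)$ are relatively open. Indeed, given $U\in\mathcal S_k(E)$, fix a small $\delta>0$. Any sufficiently close $U'\in\mathcal S_k(E)$ is reached by the polygon $U,\ U+\delta,\ U'+\delta,\ U'$.

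For $k\le0$, join $U$ to $\max(U,0)$ by $(*)$ and then scale to $0$. This works because nonnegative potentials have $\mu_k\le-1$. We now let $k\ge1$ and argue by induction on $k$.

*Step 1: adding a bubble.* Let $\mathcal K\subset\mathcal S_{k-1}(E-4\pi)$ be a compact set on which $\mu_{k-1}<0$. We claim that
$$\mathcal K+sB_\varepsilon\subset\mathcal S_k(E)$$
for every $s>1$ close enough to $1$ and all sufficiently small $\varepsilon$.

The norm bound follows from (7). For $U\in\mathcal K$ choose $\delta>0$ such that $D-U+\delta$ is invertible and $n(U-\delta)\ge k-1$. Lemma 4.1 and monotonicity give $\mu_k(U'+sB_\varepsilon)<0$ for all $U'$ near $U$ and all small $\varepsilon$. Compactness proves the claim.

By induction, $\mathcal S_{k-1}(E-4\pi)$ is nonempty when $E>4\pi k$. Adding a small constant to one of its elements makes $\mu_{k-1}$ negative. So $\mathcal S_k(E)\ne\emptyset$ in this case.

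*Step 2: every component contains a potential with a bubble.* Let $\mathcal C$ be a path component of $\mathcal S_k(E)$, and let $\beta=\inf_{U\in\mathcal C}\|U\|^2$. Start with $U\in\mathcal C$ such that $\|U\|^2<\beta+4\pi$. The following modifications keep us in $\mathcal C$ and preserve this strict bound.

1. Add a small positive constant and approximate by a smooth function.
2. Scale the potential down until $\mu_k$ first vanishes. This happens because $\mu_k(0)>0$.
3. By Lemma 3.5(a), pass to a nearby potential of an immersion $f$ with $J(f)=\{k\}$.
4. Perturb $f$ slightly so that its height function $\langle f,\mathbf k\rangle$ has a unique maximum point $x_0$, and reparametrize conformally.
5. Rotate the domain, translate and scale as in Lemma 4.2.

Now $N(x_0)=\pm\mathbf k$, and the open vertical ray above $f(x_0)$ misses the surface. Move $p$ down this ray from infinity. By Lemma 2.1(c), the potentials $U_p$ form a path with constant norm and with $J=\{k\}$. Hence, with the sign given by $N(x_0)=\pm\mathbf k$,
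$$U_0\pm B_\varepsilon+R^\pm_\varepsilon\in\mathcal C .$$

Suppose the sign were negative. Then $(*)$ would give $U_0+R^-_\varepsilon\in\mathcal C$ for small $\varepsilon$. The squared norm of this potential tends to $\mathcal W(f)-4\pi<\beta$, a contradiction. So the sign is positive. Lemma 4.2(b) now proves the last assertion of the proposition.

Choose $\delta>0$ so that $U_{\mathcal C}:=U_0+\delta$ satisfies $\|U_{\mathcal C}\|^2<E-4\pi$ and $D-U_{\mathcal C}$ is invertible. For $s>1$ close to $1$ and small $\varepsilon$, property $(*)$ gives $U_{\mathcal C}+sB_\varepsilon+R^+_\varepsilon\in\mathcal C$. Lemma 4.1 then shows that $n(U_{\mathcal C})\ge k-1$. It also shows that $R^+_\varepsilon$ can be scaled to zero inside $\mathcal S_k(E)$. Thus
$$U_{\mathcal C}\in\mathcal S_{k-1}(E-4\pi),\qquad \mu_{k-1}(U_{\mathcal C})<0,\qquad U_{\mathcal C}+sB_\varepsilon\in\mathcal C, \tag{8}$$
for every $s>1$ close enough to $1$ and all sufficiently small $\varepsilon$. By induction, $E>4\pi k$.

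*Step 3: connectedness.* Let $\mathcal C$ and $\mathcal C'$ be path components. By induction, $U_{\mathcal C}$ and $U_{\mathcal C'}$ are joined by a path in $\mathcal S_{k-1}(E-4\pi)$. Adding small positive constants in the interior of the path, we may assume $\mu_{k-1}<0$ along it. Now add $sB_\varepsilon$ to the whole path. Step 1 and (8) give $\mathcal C=\mathcal C'$. ∎

**Theorem 5.2.** *Let $k\in\mathbb Z$.*

*(a) Immersions with $k\in J(f)$ and $\mathcal W(f)<E$ exist exactly when $E>4\pi\max(k,1-k)$. They all lie in a single path component $C_k(E)$ of $\{\mathcal W<E\}$.*

*(b) If some smooth $U$ has $\|U\|^2<E$ and $k,k+1\in J(U)$, then $C_k(E)=C_{k+1}(E)$.*

*Proof.* The existence statement follows from Proposition 5.1 and the symmetry $f\mapsto-f$. By Corollary 3.3, everything else follows from this claim:

*Any two smooth potentials with $\mu_k=0$ and squared norm less than $E$ can be joined by a path of such potentials inside a finite-dimensional space.*

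Choose $E'<E$ larger than both squared norms, and $\delta>0$ with $\sqrt{E'}+\delta\sqrt{4\pi}<\sqrt E$. The ball $\mathcal B=\{U\in\mathcal P:\|U\|^2<E'\}$ is the union of the two path connected sets
$$\mathcal B\cap\{\mu_k\le0\}=\mathcal S_k(E'),\qquad \mathcal B\cap\{\mu_k\ge0\}=-\mathcal S_{1-k}(E').$$
Let $X$ be the path component of $\mathcal B\cap\{\mu_k<\delta\}$ containing the first. Let $Y$ be the path component of $\mathcal B\cap\{\mu_k>-\delta\}$ containing the second.

The sets $X$ and $Y$ are open and path connected, and their union is the convex set $\mathcal B$. The Mayer–Vietoris sequence
$$0=H_1(\mathcal B)\to\tilde H_0(X\cap Y)\to\tilde H_0(X)\oplus\tilde H_0(Y)=0$$
shows that $X\cap Y$ is path connected. It is open and contains the two given potentials. So they are joined in $X\cap Y$ by a polygon $U_t$ with smooth vertices. Since $|\mu_k(U_t)|<\delta$, the path $U_t+\mu_k(U_t)$ proves the claim. ∎

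## 6. Changing the index

**Proposition 6.1.** *For each $k\in\{-2,-1,0,1,2\}$ there is an immersion with $\mathcal W=16\pi$ and index set $\{k,k+1\}$ whose mean curvature changes sign.*

*Proof.* By the symmetry $f\mapsto-f$ it suffices to treat $k=0,1,2$. We use a *Dirac sphere*, that is, a surface with constant potential (see [Ta, BP]).

The spinor $\psi=5x_1\mathbf i-4x_2\mathbf j-x_3\mathbf k$ has no zeros on $S^2$, and it satisfies $D\psi=2\psi$. Using $\sum x_i\,dx_i=0$, one checks that $\bar\psi\,de\,\psi=2\langle\psi,de\rangle\psi-|\psi|^2de$ is the differential of
$$f=\Big(x_1(11x_1^2-16x_2^2-x_3^2),\ \ x_2(2x_2^2-25x_1^2-x_3^2),\ \ -x_3(25x_1^2+16x_2^2+13x_3^2)\Big).$$
This immersion has potential $2$. Hence $\mathcal W(f)=16\pi$ and $J(f)=\{2,3\}$. Its normal is given by $|\psi|^2N=2\langle\psi,x\rangle\psi-|\psi|^2x$.

The third component of $f$ vanishes only when $x_3=0$. It follows that the surface meets the positive first coordinate axis in exactly two points:

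* The point $(11,0,0)$ has the single preimage $(1,0,0)$, where $N=(1,0,0)$.
* The point $q=(14\sqrt{2/27},0,0)$ has the two preimages $(-\sqrt{2/27},\pm5/\sqrt{27},0)$, where $N=(\sqrt{2/3},\pm\sqrt{1/3},0)$.

By Lemma 2.1(c), $J(f_p)=\{2,3\}$ for $p=(12,0,0)$. By Lemma 4.2(b), $J(f_p)=\{1,2\}$ for $p$ on the axis between $q$ and $(11,0,0)$, for example $p=(10,0,0)$.

Near $q$ the surface consists of two transverse sheets, and this segment of the axis lies on the positive side of both. Cross one sheet at a point not on the other. This gives a centre $p$ with $J(f_p)=\{0,1\}$.

It remains to check the sign change. A potential $U\le0$ has $\mu_1\ge1$, so all three potentials are positive somewhere. A potential $U\ge0$ has $\mu_0\le-1$, so the third is negative somewhere. For $p=(p_1,0,0)$ with $p_1\in\{10,12\}$, formula (5) gives
$$U_p(-1,0,0)=2-\frac{50}{11+p_1}<0. \qquad∎$$

**Proposition 6.2.** *If $k\ge0$ and $E>4\pi\max(4,k+2)$, then $C_k(E)=C_{k+1}(E)$.*

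*Proof.* For $k\le2$ this follows from Proposition 6.1 and Theorem 5.2(b). For larger $k$ it suffices to prove the following inductive step. If $U$ is smooth with $J(U)=\{k,k+1\}$, then there are smooth potentials with index set $\{k+1,k+2\}$ and squared norm arbitrarily close to $\|U\|^2+4\pi$.

Let $V$ and $\Pi$ be as in Section 3. By Lemma 3.4(c), choose a space $F$ of smooth functions which $w\mapsto A_w$ maps isomorphically onto the Hermitian endomorphisms of $V$. Choose $a>0$ so that $0$ is the only eigenvalue of $D-U$ in $[-2a,2a]$. Fix $s>1$ close to $1$. For $w$ in a small closed ball about $0$ in $F$, put
$$T_\varepsilon(w)=D-U-w-sB_\varepsilon,\qquad T_0(w)=D-U-w.$$
Let $P_\varepsilon(w)$ be the spectral projection of $T_\varepsilon(w)$ for $[-a,a]$. Define a Hermitian endomorphism of $V$ by
$$\Theta_\varepsilon(w)=\Pi\,T_\varepsilon(w)P_\varepsilon(w)|_V .$$

Apply Lemma 4.1 to $U+2a$ and use a Neumann series in $w$. This shows that $T_\varepsilon(w)\to T_0(w)$ in the norm resolvent sense, uniformly in $w$. Hence, for small $\varepsilon$, the projection $P_\varepsilon(w)$ has rank two and maps $V$ isomorphically onto its range. Also $\Theta_\varepsilon$ is continuous and converges uniformly to $\Theta_0$.

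We have $\Theta_0(w)=-\Pi\,wP_0(w)|_V=-A_w+O(|w|^2)$. If the ball is small enough, Brouwer degree therefore gives a zero $w$ of $\Theta_\varepsilon$ for every small $\varepsilon$. At this zero $T_\varepsilon(w)P_\varepsilon(w)=0$, so both eigenvalues in $[-a,a]$ vanish.

By Lemma 4.1, $n(U-a+sB_\varepsilon+w)=n(U-a)+1=k$. So these two eigenvalues have labels $k+1$ and $k+2$. The norm of $U+w+sB_\varepsilon$ is controlled by (7). ∎

## 7. Proofs of the main theorems

### Proof of Theorem A

By Theorem 5.2 and Lemma 2.1(a), the set $\{\mathcal W<16\pi\}$ has exactly six path components, namely $C_k(16\pi)$ for $-2\le k\le3$. By Lemma 3.5(b), every element of $I(16\pi)$ is joined in $I(16\pi)$ to one of them.

By Lemma 3.5(c), the immersion of Proposition 6.1 with index set $\{k,k+1\}$ is joined in $I(16\pi)$ to both $C_k(16\pi)$ and $C_{k+1}(16\pi)$. Hence $I(16\pi)$ is path connected. This proves the $16\pi$ conjecture.

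*(a)* It suffices to show that loops in $I(16\pi)$ generate $\pi_1(\mathrm{Imm})$.

Assign to $f$ the rotation part of the field of linear maps $de(v)\mapsto df(v)$, $e\mapsto N$. By the Smale–Hirsch theorem [Sm, Hi], this is a weak homotopy equivalence $\mathrm{Imm}\to C^0(S^2,SO(3))$. The target is doubly covered by the connected group $C^0(S^2,S^3)$, and a conformal immersion lifts to $\psi/|\psi|$. The fundamental group of the cover is $\mathbb Z$, detected by the degree of maps $S^1\times S^2\to S^3$.

So $\pi_1(\mathrm{Imm})$ is abelian and is generated by two loops. One is a full rigid rotation of $e$, which has energy $4\pi$. The other is any loop of conformal immersions whose spinors close up and have degree $\pm1$. We construct such a loop with energy close to $12\pi$.

Consider the branched cover $z\mapsto z^3$ of the unit sphere. Identify $\mathbb C=\mathbb R+\mathbb R\mathbf i$, and write $de=\bar\vartheta\,\mathbf j\,dz\,\vartheta$ with $\vartheta(z)$ smooth and nonzero. The cover has spinor
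$$\psi(z)=\sqrt3\,\vartheta(z)^{-1}z\,\vartheta(z^3),$$
with an analogous formula in the chart $1/z$. So $\psi$ is smooth on $S^2$. It has exactly two zeros $y_1,y_2$, and $d\psi$ has rank two at each. Its potential is $U=|\psi|^2$, and $\|U\|^2=12\pi$.

Let $P_i\subset\mathbb H$ be the real plane orthogonal to the image of $d\psi(y_i)$. By Lemma 3.2 there is a smooth family $(U_{\xi,\zeta},\psi_{\xi,\zeta})\in\mathcal M_F$ through $(U,\psi)$, defined for small $(\xi,\zeta)\in P_1\times P_2$, with
$$\psi_{\xi,\zeta}(y_1)=\xi,\qquad\psi_{\xi,\zeta}(y_2)=\zeta .$$
By the inverse function theorem, the only zeros in this family are $y_1$ when $\xi=0$ and $y_2$ when $\zeta=0$.

Fix a small $\zeta\ne0$ and a small $r>0$. The map $(x,\xi)\mapsto\psi_{\xi,\zeta}(x)$ has exactly one zero on $S^2\times\{|\xi|\le r\}$, and that zero is nondegenerate. So the loop $|\xi|=r$ consists of immersions and has degree $\pm1$.

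*(b)* The symmetry $\rho\circ M=M\circ\sigma$ gives $J(M)=1-J(M)$. By (3), $J(M)$ has at most two elements. So $J(M)=\{0,1\}$.

Since $M$ is an unstable critical point [HM], there is a path $M_t$ with $M_0=M$ and $\mathcal W(M_t)<16\pi$ for $0<t\le t_0$. By Lemma 2.1(a), these $M_t$ have index set $\{k\}$ with $k\in\{0,1\}$. The path $\rho^{-1}\circ M_t\circ\sigma$ also starts at $M$ and has the same energies, but its index set is $\{1-k\}$.

By Theorem 5.2, the endpoint of one of these paths is joined to $e$, and the endpoint of the other to $-e$, inside $\{\mathcal W<16\pi\}$. ∎

### Proof of Theorem B

The set $I(4\pi)$ consists of the round spheres, and it has two components. Now let $4\pi n<E\le4\pi(n+1)$ with $n\ge1$. By Lemma 3.5(b) and Theorem 5.2, every path component of $I(E)$ contains one of the $2n$ nonempty sets
$$C_k(E),\qquad 1-n\le k\le n.$$

If $E<16\pi$, Lemma 2.1(a) shows that these sets lie in different components. The case $E=16\pi$ is Theorem A. If $E>16\pi$, Proposition 6.2 and the symmetry $f\mapsto-f$ give
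$$C_{2-n}(E)=\dots=C_{n-1}(E).$$
This leaves at most three components.

For $E=12\pi$, the statement about $I(E+4\pi)$ follows from Theorem A. The pair $\pm e$ shows that the constant $4\pi$ is sharp there. For $E>12\pi$ we have $E+4\pi>4\pi\max(4,n+1)$. So Proposition 6.2 and symmetry identify all $C_k(E+4\pi)$ with $1-n\le k\le n$. ∎

### Proof of Theorem C

The orientation-preserving Möbius group of $S^3$ is connected and preserves the energy. Together with the connectedness of $\mathrm{Diff}^+(S^2)$, this settles the case of round spheres.

Otherwise let $E>4\pi$ be the energy of $f$. Rotate $f$ off a fixed pole and project stereographically to $\mathbb R^3$. By Lemma 3.5(b) and Theorem 5.2, we reach some $C_k(E)$ without exceeding energy $E$.

If $k\ge2$, Proposition 5.1 provides $h\in C_k(E)$ with $h_p\in C_{k-1}(E)$. In $S^3$, the immersions $h$ and $h_p$ are joined by Möbius transformations at constant energy. If $k\le0$, the mirror image of this argument leads from $C_k(E)$ to $C_{k+1}(E)$. After finitely many steps we reach $C_1(E)$, which contains $e$. ∎
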